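\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Pointwise bounds for spherically symmetric Euler flows]{Sharp Pointwise Bounds for Spherically Symmetric Solutions of the Isentropic Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the isentropic Euler equations in $\R^n$, with any adiabatic exponent $\gamma=1+2\theta>1$ and arbitrary bounded, spherically symmetric data, have a global entropy solution whose density and velocity can blow up only at the origin. Every such solution obeys
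\[
|\mathbf u|+\rho^\theta\le CM\Big(1+\frac{Mt}{|\mathbf x|}\Big)^{\alpha},\qquad \alpha=\frac{(n-1)\theta}{(1+\sqrt\theta)^2},
\]
where $M$ bounds the left side at $t=0$ and $C=C(n,\gamma)$. The bound holds in the presence of shocks and vacuum, and after any number of implosions. The exponent is optimal for $1<\gamma<1+2/n$ and for the monatomic gas in three dimensions. The main step is a nonlocal estimate showing that fast waves leaving the origin are stopped by the gas which amplified them.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

Spherical waves in a gas gain strength as they converge. Guderley \cite{Guderley} showed that the amplitude may become infinite at the centre, and for isentropic flow this is now known to happen even from continuous or smooth data \cite{JT,MRRS,BCG,SWWZ}. These examples are self-similar or close to it. For general bounded data they raise two basic questions. Does the flow remain bounded at positive distance from the origin, also after an implosion? And how fast can it blow up at the origin? We answer both questions for the system
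\begin{equation}\label{eq:Euler}
\begin{cases}
\partial_t\rho+\dive(\rho\mathbf u)=0,\\
\partial_t(\rho\mathbf u)+\dive(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,
\end{cases}
\qquad t>0,\quad \mathbf x\in\R^n,\quad n\ge2,
\end{equation}
with $p=\kappa\rho^\gamma$ and $\gamma>1$. We put $\theta=(\gamma-1)/2$ and normalise $\kappa=\theta^2/\gamma$.

Let $r=|\mathbf x|$ and $d=n-1$. For $\rho=\rho(t,r)$ and $\mathbf u=u(t,r)\mathbf x/r$, the system becomes
\begin{equation}\label{eq:radial}
(r^d\rho)_t+(r^d\rho u)_r=0,\qquad (r^d\rho u)_t+\big(r^d(\rho u^2+p)\big)_r=d\,r^{d-1}p .
\end{equation}
We set $u=0$ where $\rho=0$, and write
\[
\sigma=\rho^\theta,\qquad c=\theta\sigma,\qquad W=\sigma+u,\qquad Z=\sigma-u,\qquad N=\sigma+|u|=\max\{W,Z\}.
\]
Thus $c$ is the sound speed, and $W$ and $Z$ are the outgoing and incoming Riemann invariants. Our only assumption on the measurable data $(\rho_0,u_0)$ is that, for some $M>0$,
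\begin{equation}\label{eq:data}
\rho_0\ge0,\qquad |u_0|+\rho_0^\theta\le M .
\end{equation}

Let $\av{\cdot}$ denote the average over $s\in(-1,1)$ with respect to the probability density proportional to $(1-s^2)^\lambda$, where $\lambda=(1-\theta)/2\theta$. For $\psi\in C^1(\R)$, the weak entropy pair of \cite{LPT} and its geometric source are
\[
\eta^\psi=\rho\av{\psi(v)},\qquad q^\psi=\rho\av{(u+cs)\psi(v)},\qquad S^\psi=\rho c\av{s(\psi(v)-u\psi'(v))},\qquad v=u+\sigma s .
\]
The choices $\psi=1,\,v,\,v^2/2$ give mass, momentum and energy, with $S^\psi=0,\,p,\,0$. The next definition covers both the whole space ($a=0$) and the exterior of a solid ball of radius $a>0$.

\begin{definition}\label{def:sol}
Let $a\ge0$ and $T>0$. A pair $(\rho,u)$ with $\rho\ge0$ is an \emph{entropy solution} on $[0,T]\times(a,\infty)$ if the following hold.
\begin{enumerate}
\item[(i)] $N$ is bounded on $\{r\ge r_0\}$ for each $r_0>0$, and $\rho N^3r^d$ is integrable on bounded sets.
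\item[(ii)] For every convex $\psi\in C^1(\R)$ and every Lipschitz $\varphi\ge0$ with compact support in $[0,T)\times(a,\infty)$,
\begin{equation}\label{eq:entropy}
\int_0^T\!\!\int_a^\infty\Big(\eta^\psi\varphi_t+q^\psi\varphi_r+\frac drS^\psi\varphi\Big)r^d\,dr\,dt+\int_a^\infty\eta^\psi(\rho_0,u_0)\varphi(0,r)r^d\,dr\ge0 .
\end{equation}
\item[(iii)] For $\psi=\pm1$ and $\psi=v^2$, the support of $\varphi$ may meet $\{r=a\}$. If $a>0$, the same is required for all even convex $\psi$.
\end{enumerate}
The solution is \emph{global} if this holds for every $T$.
\end{definition}

When $a=0$, condition (iii) says that the origin neither creates nor absorbs mass, and creates no energy. By (i) and a cut-off, the momentum equation holds for all test functions with $\varphi(t,0)=0$. Hence an entropy solution is a weak solution of \eqref{eq:Euler} in all of $\R^n$, see \cite[Appendix]{Schrecker}. Our main result is the following.

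\begin{theorem}\label{thm:main}
Let $n\ge2$ and $\gamma>1$, let the data satisfy \eqref{eq:data}, and set
\[
\alpha=\frac{(n-1)\theta}{(1+\sqrt\theta)^2}.
\]
\begin{enumerate}
\item[(i)] There exists a global entropy solution in the whole space.
\item[(ii)] There is a constant $C=C(n,\gamma)$ such that every entropy solution, for any $a\ge0$ and $T>0$, satisfies
\begin{equation}\label{eq:main}
|u(t,r)|+\rho(t,r)^\theta\le CM\Big(1+\frac{Mt}{r}\Big)^\alpha\quad\text{almost everywhere.}
\end{equation}
\item[(iii)] If $1<\gamma<1+2/n$, or if $(n,\gamma)=(3,5/3)$, then {\rm(ii)} is false, already for $a=0$, with any smaller exponent.
\end{enumerate}
\end{theorem}

For a monatomic gas in three dimensions, for example, the velocity is $O(r^{-(2-\sqrt3)})$ and the density is $O(r^{-(6-3\sqrt3)})$ as $r\to0$, uniformly on bounded time intervals. The number $1+\alpha$ is the limiting blow-up speed $r_+$ of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, and part (iii) follows from their profiles and those of Shao, Wang, Wei and Zhang \cite{SWWZ}. In this range of $\gamma$, therefore, self-similar flows come arbitrarily close to the strongest possible radial implosion. We do not claim optimality for the remaining $\gamma$, and we do not address uniqueness.

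There are two earlier approaches to large spherically symmetric data. The first uses only the energy. Chen--Perepelitsa \cite{CP} and Chen--Schrecker \cite{CS} constructed finite-energy solutions by vanishing viscosity. Schrecker \cite{Schrecker} proved that $\rho|u|^3+\rho^{\gamma+\theta}$ is integrable up to the origin, deduced that these solutions solve \eqref{eq:Euler} in $\R^n$, and pointed to the question of the rate of blow-up. Chen--Wang \cite{CW} treated positive far-field density. These results exclude concentration of mass, but give no pointwise bound at any radius.

The second approach uses invariant regions for the characteristic equations
\begin{equation}\label{eq:char}
Z_t+(u-c)Z_r=-\frac{dcu}{r},\qquad W_t+(u+c)W_r=-\frac{dcu}{r}.
\end{equation}
It has given global bounded solutions containing the origin for outgoing data, $u_0\ge\rho_0^\theta$ (Chen \cite{Chen}, see also \cite{HLY}). Incoming flow has been treated outside a solid ball, by Chen--Glimm \cite{CG}, Tsuge \cite{Tsuge} and Huang--Li--Yuan \cite{HLY}. Tsuge bounded $Z$ by a negative power of $r$, and Huang--Li--Yuan found that the power $r^{-\alpha}$ is admissible. Our first estimate carries their bound over to arbitrary entropy solutions, up to the origin.

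\begin{proposition}\label{prop:in}
Every entropy solution with data \eqref{eq:data} satisfies
\[
Z\le2M\max\{1,(R_0/r)^\alpha\},\qquad R_0=\tfrac12d\theta MT .
\]
\end{proposition}

The difficulty lies with $W$. The invariant region of \cite{HLY} bounds $W$ by a constant which is at least the bound for $Z$ at the wall. This is of order $a^{-\alpha}$, so the estimate is lost at \emph{every} radius as $a\to0$. No decreasing function of $r$ can replace this constant: by \eqref{eq:char}, a large value of $W$ travels through near-vacuum almost unchanged. One must therefore show that an implosion cannot throw gas to a fixed distance at arbitrarily high speed. This is our main new estimate.

\begin{proposition}\label{prop:out}
There are constants $L,V\ge1$, depending only on $n$ and $\gamma$, with the following property. If an entropy solution with data \eqref{eq:data} satisfies $Z\le k$ for $r\ge R$, where $k\ge M$ and $R>0$, then $W\le Vk$ for $r\ge LR$.
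\end{proposition}

The paper is organised as follows. In \S\ref{sec:in} we prove a comparison principle for $Z$, deduce Proposition \ref{prop:in}, and show that a ball containing little mass amplifies little. In \S\ref{sec:out} we prove Proposition \ref{prop:out}, and in \S\ref{sec:proof} we prove Theorem \ref{thm:main}. The Appendix constructs the local solutions outside a ball which we use as approximations.

\section{Incoming waves}\label{sec:in}

In this section and the next, $(\rho,u)$ is an entropy solution on $[0,T]\times(a,\infty)$, extended by vacuum to $r\le a$. Statements on a time interval refer to its intersection with $[0,T]$. Pointwise inequalities hold almost everywhere, and differential inequalities for spatial integrals hold in distributions. Constants $C$ depend only on $n$ and $\gamma$ unless we say otherwise. We write $v_\pm=\max\{\pm v,0\}$ and $\cL=\partial_t+(u-c)\partial_r$.

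We shall often use the enclosed mass
\[
m(t,r)=\int_0^r\rho(t,y)y^d\,dy .
\]
By Definition \ref{def:sol}(iii), it has a representative which is locally Lipschitz on $\{r>0\}$, takes its initial values, and satisfies
\begin{equation}\label{eq:m}
m_r=\rho r^d,\qquad m_t=-\rho ur^d,\qquad \cL m=-\rho cr^d .
\end{equation}
The energy inequality bounds $\int_0^1\rho^\gamma r^d\,dr$ uniformly in $t$. Hence $m(t,r)\to0$ as $r\downarrow a$, uniformly in $t$.

The following comparison principle uses rapidly growing entropies, an idea going back to Lax \cite{Lax}. It needs no boundary condition at $r=a$, because incoming waves cross particle paths in one direction only.

\begin{lemma}\label{lem:comp}
Let $0\le t_1<t_2\le T$. Let $h$ take values in $(0,\infty]$, with $1/h$ bounded and Lipschitz on $[t_1,t_2]\times[r_0,\infty)$ for each $r_0>a$. Suppose that either $h(t_1,\cdot)=\infty$, or $t_1=0$ and $h(0,\cdot)\ge M$. If
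\begin{equation}\label{eq:barrier}
rZ\,\frac{\cL h}{h}+dcu\ge0\quad\text{on }\{Z>h\},
\end{equation}
then $Z\le h$ on $[t_1,t_2]\times(a,\infty)$.
\end{lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth and non-decreasing, with $\chi=0$ near $0$ and $\chi=1$ for large arguments. On the support of $\chi(m)$, the quantity $r-a$ is bounded below, so $N\le\bar N$ there for some $\bar N$. In this proof, constants may depend on the solution, $h$ and $\chi$, but not on the integer $j\ge2$.

Take $\psi=v_-^j$. Without the weight $r^d$, inequality \eqref{eq:entropy} reads
\[
\eta^\psi_t+q^\psi_r+\frac dr\big(u\eta^\psi-j\rho cu\av{sv_-^{j-1}}\big)\le0 .
\]
We test it with $h^{-j}\chi(m)e^{-r}$. By \eqref{eq:m}, the derivatives of $\chi(m)$ contribute a non-negative multiple of $q^\psi-u\eta^\psi=\rho c\av{s\psi}$, which is non-positive since $\psi$ is non-increasing. Thus $I_j(t)=\int\eta^\psi h^{-j}\chi(m)e^{-r}dr$ satisfies
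\[
I_j'\le CI_j+j\int\rho\av{E}\chi(m)e^{-r}dr,\qquad
E=-\frac{v_-^j}{h^j}\,\frac{h_t+(u+cs)h_r}{h}+\frac{dcu}{r}\,\frac{sv_-^{j-1}}{h^j}.
\]
Put $y=\sigma(1+s)\ge0$, so that $v_-=(Z-y)_+$ and $cs=-c+\theta y$. Where $v_-\le h$, we have $|E|\le C$ by the assumptions on $1/h$. Where $v_->h$, we have $Z>h$, and \eqref{eq:barrier} gives
\[
E=-\frac{v_-^j}{h^j}\Big(\frac{\cL h}{h}+\theta y\frac{h_r}{h}+\frac{du}{r}\,\frac{c-\theta y}{Z-y}\Big)\le Cy\,\frac{v_-^j}{h^j}.
\]

Fix $\eps>0$. We claim that $\av{yv_-^j}\le2\eps\av{v_-^j}$ for large $j$, uniformly for $N\le\bar N$. This is clear if $Z\le\eps$. If $Z>\eps$, the set $\{y>\eps\}$ contributes at most $2\bar N(Z-\eps)^j$ to the left side, while
\[
\av{v_-^j}\ge(Z-\eps/2)^j\av{\mathbf 1_{\{\bar N(1+s)\le\eps/2\}}} .
\]
The ratio of these two quantities tends to zero uniformly, which proves the claim.

Hence $I_j'\le C(1+j\eps)I_j+Cj$ for large $j$, and $I_j(t_1+)\le C$. As $\eps$ is arbitrary, Gronwall's inequality gives $\limsup_j(\int I_j\,dt)^{1/j}\le1$. Therefore $v_-\le h$ for almost every $(t,r,s)$ with $\rho\chi(m)>0$, so $Z\le h$ at such points. Varying $\chi$, we obtain $Z\le h$ on $\{m>0\}$. On $\{m=0\}$ we have $m_r=0$, so $\rho=0$ and $Z=0$.
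\end{proof}

For $h=r^{-b}$, the left side of \eqref{eq:barrier} is
\[
Q_b:=b(c-u)Z+dcu=b(u^2+\theta\sigma^2)+\big(d\theta-b(1+\theta)\big)\sigma u .
\]
Set $\nu=\theta/(1+\theta)$ and $\beta=d\nu$. The exponents $\alpha$ and $\beta$, which are those of Huang--Li--Yuan and of Tsuge, satisfy
\begin{equation}\label{eq:Q}
Q_\alpha=\alpha(u+\sqrt\theta\,\sigma)^2\ge0,\qquad Q_\beta=\beta(u^2+\theta\sigma^2)\ge\beta\nu Z^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:in}]
Let $Y(t)$ be the essential supremum of $Z_+$ on $[0,t]\times[R_0,\infty)$, and put
\[
H(t)=M\exp\Big(\frac{d\theta}{4R_0}\int_0^tY\Big),\qquad h=H(t)\max\{1,(R_0/r)^\alpha\}.
\]
Condition \eqref{eq:barrier} holds for $r<R_0$ by \eqref{eq:Q}, and for $r>R_0$ because $-4\sigma u\le Z^2$. So $Z\le h$, and in particular $Y\le H$. Then $H'\le d\theta H^2/4R_0$, which gives $H\le2M$ on $[0,T]$.
\end{proof}

We next localise this estimate in time and improve it when the mean density is small. The improvement uses a barrier depending on $m$. Barriers containing integrals of conserved quantities have been used in one dimension by Tsuge and his collaborators, see \cite{LST}.

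\begin{lemma}\label{lem:local}
There is $B=B(n,\gamma)\ge1$ such that the following holds. Let $M\le1\le k$, $R>0$ and $t_1<t_2$, where $t_1$ may be negative. Suppose that, for $t\in[t_1,t_2]$,
\[
Z\le k\ \text{ for }r\ge R,\qquad m(t,R)\le\mu ,
\]
and put $D=\mu k^{-1/\theta}R^{-n}$. Then, for $t\in[t_1+BR,t_2]$,
\begin{enumerate}
\item[(a)] $Z\le k(R/r)^\beta$ for $r\le R$;
\item[(b)] $Z\le k\exp(BD^\nu)$ for $r\ge R/2$;
\item[(c)] $m(t,R)\le Bk^{1/\theta}R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $R>a$ and $\mu>0$. We define barriers $h\ge k$ for $r\le R$, extend them by $h(t,r)=h(t,R)$ for $r>R$, and apply Lemma \ref{lem:comp} from time $\max\{t_1,0\}$. Condition \eqref{eq:barrier} then needs checking only for $r<R$. It is preserved under taking maxima.

(a) Let $B_0=1/\beta\nu$ and $h_0=B_0R(t-t_1)^{-1}(R/r)^\beta$. Where $Z>h_0$, \eqref{eq:Q} gives
\[
rZ\frac{\cL h_0}{h_0}+dcu=Q_\beta-\frac{rZ}{t-t_1}\ge0 .
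\]
Hence $Z\le\max\{h_0,k(R/r)^\beta\}$, which proves (a) for $t\ge t_1+B_0R$.

(b) Let $\eps=C_1D^\nu$, where $C_1^{1/\nu}=2^nd(d\theta)^{1/\theta}$. We show that $Z\le ke^{2\eps}$ for $r\ge R/2$. If $\eps\ge\beta$, this follows from (a). Otherwise, put
\[
h_1=k\,e^{\eps(1-m/\mu)}\cdot
\begin{cases}(R/r)^\eps,& R/2\le r\le R,\\ 2^\eps(R/2r)^\beta,& r<R/2.\end{cases}
\]
By \eqref{eq:m}, the left side of \eqref{eq:barrier} is $\eps\rho cr^nZ/\mu+Q_b$, with $b=\eps$ or $b=\beta$ respectively. Only the case $b=\eps$ needs attention. If $u\ge0$, then
\[
Q_\eps=\frac\eps\beta Q_\beta+\Big(1-\frac\eps\beta\Big)dcu\ge0 .
\]
If $u<0$ and $Z>h_1$, then $Q_\eps\ge|u|(\eps k-dc)$, so we may suppose that $dc>\eps k$. In that case
\[
\frac{\eps\rho r^n}{\mu}\ge\frac{\eps^{1/\nu}}{2^n(d\theta)^{1/\theta}D}=d,
\]
and so $\eps\rho cr^nZ/\mu\ge dc|u|\ge-Q_\eps$. Thus $Z\le\max\{h_0,h_1\}$, which proves (b) for $t\ge t_1+2^\beta B_0R$.

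(c) Let $h=k(R/r)^\beta$, $\bar\rho=h^{1/\theta}$ and $\bar m(r)=\int_0^r\bar\rho\,y^d\,dy$. Since $\beta/\theta<d$, we have $\bar m(R)\le k^{1/\theta}R^n$. For $t\ge t_1+B_0R$ and $r\le R$, the bound $Z\le h$ and convexity in $\rho$ give
\[
\rho u\ge\rho(\rho^\theta-h)\ge\theta h(\rho-\bar\rho).
\]
By \eqref{eq:m}, $m-\bar m$ is therefore non-increasing along the curves $\dot r=\theta h(r)$. Followed backwards from $(t,R)$, such a curve reaches $r=a$ or $t=0$ within time $R/\theta$, and $m\le\bar m$ there. This proves (c) for $t\ge t_1+(B_0+1/\theta)R$.
\end{proof}

\section{Outgoing waves}\label{sec:out}

We first describe the idea behind Proposition \ref{prop:out}. By \eqref{eq:char}, $W$ grows only where $u<0$, that is, where $W<Z$. A fast outgoing wave must therefore start from a strongly amplified incoming one. By Lemma \ref{lem:local}(b), amplification requires mass. We use this to find a shell around the point of amplification which carries a fixed fraction of the nearby mass, and outside whose inner radius $Z$ is still of moderate size (Lemma \ref{lem:scale}). A dispersive estimate shows that the energy per unit mass in the shell is moderate, whatever the earlier history (Lemma \ref{lem:energy}). A fast wave could cross the shell only by giving it more momentum than is available (Lemma \ref{lem:shield}). The last two estimates are homogeneous in the mass of the shell, so no lower bound on the density is needed.

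We begin with some properties of the entropies. Note that
\begin{equation}\label{eq:s2}
\av{s^2}=\theta/\gamma<\tfrac12,\qquad p=\rho c\sigma\av{s^2}.
\end{equation}

\begin{lemma}\label{lem:alg}
{\rm(a)} We have $q^{v|v|}\ge C^{-1}\rho N^3$ and $S^{v_-^2}\le0$.

{\rm(b)} Let $0<K\le V$ and $\psi=(v-V)_+^2$, and suppose that $Z\le K$. Then $S^\psi\le0$. If $W\le V$, then $\eta^\psi=q^\psi=0$. If $W>V$, then $\eta^\psi>0$, and the speed $b=q^\psi/\eta^\psi$ satisfies
\begin{equation}\label{eq:speed}
b\ge u\ge\frac{V-K}2,\qquad \rho(b-u)(u+K)\ge\frac43\,p .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is from \cite{LPT}. It holds because $u\av{v|v|}+c\av{sv|v|}$ is homogeneous of degree three in $(\sigma,u)$, and positive unless $\sigma=u=0$.

An integration by parts in $s$ shows that $S^\psi$ is a non-negative multiple of $\av{(1-s^2)(\psi'-u\psi'')}$. For $\psi=v_-^2$, this average equals $2\sigma\av{(1-s^2)s\mathbf 1_{\{v<0\}}}\le0$. For $\psi=(v-V)_+^2$ and $\sigma>0$, it equals
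\[
2\av{(1-s^2)(\sigma s-V)\mathbf 1_{\{s>s_0\}}},\qquad s_0=(V-u)/\sigma .
\]
This is clearly non-positive if $|s_0|\ge1$. If $|s_0|<1$, the mean of $s$ over $(s_0,1)$ with weight $(1-s^2)^{\lambda+1}$ is at most the midpoint $(1+s_0)/2$, since the weight decreases in $|s|$. As $\sigma(1+s_0)/2=(Z+V)/2\le V$, we again obtain $S^\psi\le0$.

The statements on the vanishing and sign of $\eta^\psi$ hold because $v$ ranges over $(-Z,W)$. Suppose $W>V$. Then $2u=W-Z\ge V-K$, and $\tilde u=u+K\ge\sigma>0$. The ratio $\psi(v)/(v+K)^2$ is non-decreasing for $v>-K$. Chebyshev's integral inequality and \eqref{eq:s2} therefore give
\[
b-u=c\,\frac{\av{s\psi}}{\av\psi}\ge c\,\frac{\av{s(v+K)^2}}{\av{(v+K)^2}}=\frac{2c\tilde u\sigma\av{s^2}}{\tilde u^2+\sigma^2\av{s^2}}\ge\frac{4p}{3\rho\tilde u}.\qedhere
\]
\end{proof}

The scaling $(\sigma,u)\mapsto k^{-1}(\sigma,u)(Rt/k,Rr)$ preserves Definition \ref{def:sol}, with new values of $a$ and $T$. For the rest of this section we may therefore assume that
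\begin{equation}\label{eq:norm}
M\le1,\qquad Z\le1\ \text{ for }r\ge1 .
\end{equation}
We put $A=4B$, with $B$ from Lemma \ref{lem:local}.

\begin{lemma}\label{lem:scale}
There is $K=K(n,\gamma)\ge1$ such that, with $\delta=1/(3K)$ and $J_\eps=[t_0-3A\eps,t_0+2\delta\eps]$, every $t_0\in[0,T]$ is of one of the following types.
\begin{enumerate}
\item[(Q)] \emph{Quiet}: $a>0$, and $Z\le K$ for all $r$ and all $t$ near $t_0$.
\item[(T)] \emph{Thin}: $a=0$, and for every $\eps=2^{-j}$ with $j\ge2$,
\begin{equation}\label{eq:H1}
Z\le K\ \text{ on }J_\eps\times[\eps,\infty),\qquad m(\cdot,4\eps)\le2^{n+1}\mu\ \text{ on }J_\eps ,
\end{equation}
where $\mu=C\eps^{n+1}$.
\item[(S)] \emph{Shielded}: there are $\eps\in(a,1]$, $\mu>0$ and $t^*\in[t_0-2A\eps,t_0+2\delta\eps]\cap[0,T]$ such that \eqref{eq:H1} holds and
\begin{equation}\label{eq:H2}
m(t^*,2\eps)=\mu,\qquad m(t,\eps)\le\mu/2\ \text{ for }|t-t_0|\le\delta\eps .
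\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta>0$ be arbitrary for now. The constant $K$ will not depend on it. For $j\ge0$, define
\[
r_j=2^{-j},\qquad I_j=[t_0-Ar_j,t_0+\delta r_j],\qquad \mu_j=\max_{I_j}m(\cdot,r_j),
\]
and, starting from $k_0=1$,
\[
D_j=\mu_jk_j^{-1/\theta}r_j^{-n},\qquad k_{j+1}=k_j\min\{2^\beta,\exp(BD_j^\nu)\}.
\]
By \eqref{eq:norm}, Lemma \ref{lem:local}(a),(b) and induction, $Z\le k_j$ on $I_j\times[r_j,\infty)$. Part (c) of that lemma gives $D_0\le B$ (take $t_1<-B$) and $D_{j+1}\le2^nB$. Part (a) also gives
\begin{equation}\label{eq:twodown}
Z\le4^\beta k_j\quad\text{on }J_\eps\times[\eps,\infty),\qquad\text{where }\eps=r_{j+2}.
\end{equation}

Suppose first that $\mu_j\le2^{-n-1}\mu_{j-1}$ for all $j\ge1$. Then $\mu_j\le Br_j^{n+1}$ and $D_j\le2^{-j}B$, so $k_j\le C$ for all $j$. If $K$ is large enough, \eqref{eq:twodown} shows that $t_0$ is thin when $a=0$ and quiet when $a>0$.

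Otherwise, let $i\ge1$ be the first index with $\mu_i>2^{-n-1}\mu_{i-1}$. Then $D_i>0$, and $D_j\le2^{-j}B$ for $j<i$. Whenever $\mu_{j+1}>\mu_j/2$, we have
\[
D_{j+1}\ge2^{\,n-1-\beta/\theta}D_j=2^\beta D_j .
\]
As the $D_j$ are bounded, there is a first index $l\ge i$ with $\mu_{l+1}\le\mu_l/2$. Moreover, $D_j\le2^{-\beta(l-j)}2^nB$ for $i\le j\le l$. Hence $\sum_{j\le l}D_j^\nu\le C$, and so $4^\beta k_{l-1}\le K$ for a suitable $K=K(n,\gamma)$. By the choice of $i$ and $l$, we also have $\mu_l>0$ and $\mu_{l-1}\le2^{n+1}\mu_l$. Take $\eps=r_{l+1}$ and $\mu=\mu_l$, and use \eqref{eq:twodown} with $j=l-1$. Then $t_0$ is shielded if $\eps>a$, and quiet if $\eps\le a$.
\end{proof}

The next lemma uses the flux of the entropy $v|v|$, as in \cite{LPT,Schrecker}. Here the flux acts as a superlinear damping, which gives a bound independent of the initial energy.

\begin{lemma}\label{lem:energy}
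Suppose \eqref{eq:H1} holds for some $\eps>a$ and $\mu>0$. Then, with $J=[t_0-2A\eps,t_0+2\delta\eps]$,
\[
\esssup_{t\in J}\int_a^{3\eps}\rho N^2r^d\,dr+\frac1\eps\int_J\int_a^{3\eps}\rho N^3r^d\,dr\,dt\le C\mu .
\]
\end{lemma}

\begin{proof}
We use only \eqref{eq:H1} and $M\le1$. After dilating $t$ and $r$, we may thus take $\eps=1$. Let $\zeta=\min\{1,(4-r)_+\}$ and $x=r-a$, and for $a\le r\le4$ put
\[
\psi_r(v)=8v^2-xv|v|=(8-x)v^2+2xv_-^2=(8-x)v|v|+16v_-^2 .
\]
We test the inequality for $v^2$ with $(8-x)\zeta$, and the inequality for $v_-^2$ with $2x\zeta$. The first is allowed by Definition \ref{def:sol}(iii). For the second, we drop the source by Lemma \ref{lem:alg}(a), replace $x$ by $(x-x_0)_+$, and let $x_0\downarrow0$ using Definition \ref{def:sol}(i). Adding the results, we find that $\mathcal E=\int\zeta\eta^{\psi_r}r^d\,dr$ satisfies
\[
\mathcal E'+\int\zeta q^{v|v|}r^d\,dr\le-\int_3^4q^{\psi_r}r^d\,dr\quad\text{on }J_1 .
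\]
For $3\le r\le4$ we have $v_-\le K$, so $q^{\psi_r}\ge C^{-1}\rho N^3-C\rho N\ge-C\rho$. With $\mathcal D=\int\zeta\rho N^3r^d\,dr$, we obtain
\begin{equation}\label{eq:ED}
\mathcal E'+C^{-1}\mathcal D\le C\mu .
\end{equation}
Since $4v^2\le\psi_r\le12v^2$, the quantity $\mathcal E$ is comparable to $\int\zeta\rho N^2r^d\,dr$. H\"older's inequality gives $\mathcal E\le C\mathcal D^{2/3}\mu^{1/3}$, and hence
\[
(\mathcal E/\mu)'\le C-C^{-1}(\mathcal E/\mu)^{3/2}.
\]
If $t_1=t_0-3A>0$, this implies $\mathcal E\le C\mu(1+(t-t_1)^{-2})$. If $t_1\le0$, then $\mathcal E(0+)\le C\mu$ because $M\le1$, and a bound of this form persists. In both cases $\mathcal E\le C\mu$ on $J$. Integrating \eqref{eq:ED} over $J$ completes the proof.
\end{proof}

We now show that fast waves cannot cross the shell found in Lemma \ref{lem:scale}. This is expressed by a cut-off function which does not increase along them.

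\begin{lemma}\label{lem:shield}
There are $L\ge4$ and $V\ge2K$, depending only on $n$ and $\gamma$, with the following property. If $t_0$ is shielded at scale $\eps$, there is a Lipschitz function $\Phi:[0,T]\times[a,\infty)\to[0,1]$ such that
\[
\Phi=0\ \text{ on }\{|t-t_0|\le\delta\eps/4,\ r\le\eps\},\qquad \Phi=1\ \text{ on }\{r\ge L\eps\},
\]
and, for $\psi=(v-V)_+^2$,
\begin{equation}\label{eq:mono}
\eta^\psi\Phi_t+q^\psi\Phi_r\le0\quad\text{on }\{Z\le K\}.
\end{equation}
\end{lemma}

\begin{proof}
Again we dilate so that $\eps=1$. Let $\tilde u=u+K$. By \eqref{eq:H1}, $\tilde u\ge\sigma\ge0$ on $J_1\times[1,\infty)$. Put
\[
t_*=\min\{t^*,(t_0-\delta)_+\},\qquad I=[t_*,t_0+\delta].
\]
For $r\ge1$ we have $m_t-Km_r=-\rho\tilde ur^d\le0$. Since $K(t^*-t_*)\le3K\delta=1$, it follows from \eqref{eq:H2} that $m(t_*,3)\ge\mu$. Define
\[
f(m)=(1-m/\mu)_+,\qquad F(m)=\int_0^mf .
\]
Then $f(m(t_*,r))=0$ for $r\ge3$. As $u$ is bounded for $r\ge1$ and $m_t+um_r=0$, the function $f(m)$ is Lipschitz with bounded support in $I\times[1,\infty)$. The constants $C$ below do not depend on $L$ or $V$.

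\emph{Step 1: the energy of the shell.} The convex function $\frac12(v+K)^2$ generates the entropy $e=\frac12\rho\tilde u^2+p/(\gamma-1)$, with flux $ue+p\tilde u$ and source $S=Kp$. We test with $\xi(r)f(m)$, where $\xi=\min\{1,(r-1)_+\}$. The derivatives of $f(m)$ contribute $\xi f'(m)\rho p\tilde ur^{2d}\le0$. Hence $\mathcal F=\int\xi f(m)er^d\,dr$ satisfies
\[
\mathcal F'\le C\mathcal F+C\int_1^2\rho(1+N^3)r^d\,dr\quad\text{on }I .
\]
Lemma \ref{lem:energy} bounds both $\mathcal F(t_*+)$ and the time integral of the last term by $C\mu$. It also bounds $\int_1^2er^d\,dr$. Moreover, $\int f(m)\rho r^d\,dr\le F(\mu)=\mu/2$. By the Gronwall and Cauchy--Schwarz inequalities,
\begin{equation}\label{eq:shell}
\int_1^\infty f(m)(\rho\tilde u+p)r^d\,dr\le C\mu\quad\text{on }I .
\end{equation}

\emph{Step 2: the shell stays close.} The integral $\int_3^\infty(F(\mu)-F(m))\,dr$ vanishes at $t_*$. Its time derivative is $\int_3^\infty f(m)\rho ur^d\,dr$, which is at most $C\mu$ by \eqref{eq:shell}. The integrand is non-negative and non-increasing in $r$, so
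\[
(L-3)\big(F(\mu)-F(m(t,L))\big)\le C\mu\quad\text{on }I .
\]
We fix $L$ so large that the first inequality below holds. The second follows from \eqref{eq:H2}.
\begin{equation}\label{eq:gap}
F(m(t,L))\ge\tfrac7{16}\mu,\qquad F(m(t,1))\le F(\mu/2)=\tfrac6{16}\mu\qquad\text{for }|t-t_0|\le\delta .
\end{equation}

\emph{Step 3: the momentum balance.} On $I\times[1,\infty)$, let
\[
P(t,r)=\int_r^\infty f(m)\rho\tilde u\,y^d\,dy .
\]
Then $0\le P\le C\mu$ by \eqref{eq:shell}, and $P_r=-f\rho\tilde ur^d$, where $f=f(m)$. From \eqref{eq:radial} and \eqref{eq:m},
\[
(f\rho\tilde ur^d)_t+\big(f(\rho u\tilde u+p)r^d\big)_r=d\,fp\,r^{d-1}+f'(m)\rho p\,r^{2d}.
\]
Hence $P$ is Lipschitz. Since $f'\le0$, \eqref{eq:shell} gives a constant $C_2=C_2(n,\gamma)$ with
\[
P_t\le f(\rho u\tilde u+p)r^d+C_2\mu .
\]
Define
\[
G=\frac V8F(m)+P-C_2\mu(t-t_0).
\]
At points where $W>V$, let $b$ be the speed in Lemma \ref{lem:alg}(b). There we have $2\tilde u\ge\tilde u+\sigma>V$, so $\tilde u-V/8\ge\frac34\tilde u$. Thus, by \eqref{eq:speed},
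\begin{equation}\label{eq:G}
G_t+bG_r\le fr^d\Big(p-\rho(b-u)\big(\tilde u-\tfrac V8\big)\Big)\le0 .
\end{equation}

\emph{Step 4: the cut-off.} For $|t-t_0|\le\delta$, \eqref{eq:gap} gives
\[
G(t,1)\le g_1:=\big(\tfrac{6}{128}V+C\big)\mu,\qquad G(t,L)\ge g_2:=\big(\tfrac7{128}V-C\big)\mu .
\]
Fix $V\ge\max\{2K,16L/\delta\}$ so large that $g_1<g_2$. Let $\Theta(x)=\min\{1,x_+\}$. For $|t-t_0|\le\delta$, set $\Phi_1=\Theta\big((G-g_1)/(g_2-g_1)\big)$ on $1\le r\le L$, and extend it continuously by $0$ for $r<1$ and by $1$ for $r>L$. Set also
\[
\Phi_2=\Theta\Big(\frac4\delta(t_0-t)-1\Big),\qquad \Phi_3=\Theta\Big(\frac4\delta\Big(t-t_0-\frac{4r}V\Big)-1\Big).
\]
Each of these functions satisfies \eqref{eq:mono}. For $\Phi_1$ this follows from \eqref{eq:G}, for $\Phi_2$ it is clear, and for $\Phi_3$ it holds because $b\ge V/4$ by \eqref{eq:speed}. Hence $\Phi=\max\{\Phi_1,\Phi_2,\Phi_3\}$ satisfies \eqref{eq:mono}. Since $4L/V\le\delta/4$, we have $\Phi=1$ for all $r$ when $|t-t_0|\ge3\delta/4$. We extend $\Phi$ by $1$ to the remaining times.
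\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:out}]
Assume \eqref{eq:norm}, and take $L$ and $V$ from Lemma \ref{lem:shield}. We must show that $W\le V$ for $r\ge L$.

Fix $\eps=2^{-j}$ with $j\ge2$, and choose a maximal $\delta\eps/2$-separated set of thin times. It has at most $C(1+T/\eps)$ elements $t_0$, and the open intervals $|t-t_0|<\delta\eps$ cover all thin times. For each such $t_0$, take a cut-off $\Phi$ with values in $[0,1]$ and $|\nabla\Phi|\le C/\eps$, which vanishes on $\{|t-t_0|\le\delta\eps,\ r\le\eps\}$ and equals $1$ outside $\{|t-t_0|\le2\delta\eps,\ r\le2\eps\}$. By Lemma \ref{lem:energy},
\begin{equation}\label{eq:thin}
\iint\rho(1+N^3)|\nabla\Phi|\,r^d\,dr\,dt\le C\eps^{n+1}.
\end{equation}

The times not yet covered form a compact set, and each is quiet or shielded. A quiet time has a neighbourhood in which $Z\le K$. A shielded time has a neighbourhood in which the function of Lemma \ref{lem:shield} vanishes on $\{Z>K\}$ and near $r=a$. Choose a finite subcover, and let $\Psi$ be the minimum of $1$ and all the cut-offs selected, thin or shielded. Then $\Psi$ is Lipschitz and equals $1$ for $r\ge L$. Both $\Psi$ and $\nabla\Psi$ vanish almost everywhere on $\{Z>K\}$. If $a=0$, there are no quiet times, so $\Psi$ also vanishes near $r=0$.

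We may therefore use $\varphi=(T-t)e^{-r}\Psi$ in \eqref{eq:entropy}, with the even function $\psi=(|v|-V)_+^2$. The initial term is zero. On $\{Z\le K\}$, this $\psi$ generates the same $\eta^\psi,q^\psi,S^\psi$ as $(v-V)_+^2$, so $q^\psi\ge0$ and $S^\psi\le0$ there by Lemma \ref{lem:alg}. At almost every point, $\nabla\Psi$ is zero or is the gradient of one of the cut-offs. Using \eqref{eq:mono} for the shielded ones and \eqref{eq:thin} for the thin ones, we obtain
\[
\int_0^T\!\!\int_L^\infty\eta^\psi e^{-r}r^d\,dr\,dt\le CT(1+T/\eps)\,\eps^{n+1}.
\]
Letting $\eps\to0$ gives $\eta^\psi=0$, and hence $W\le V$, for $r\ge L$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first recall the theory of the planar system, that is, \eqref{eq:radial} with $d=0$ and space variable $x\in\R$. It was begun by DiPerna \cite{DiPerna}, extended by Ding, Chen and Luo (see \cite{DCL}), and completed for all $\gamma>1$ in \cite{LPT,LPS}. We write $U=(\rho,\rho u)$. The sets $\{N\le M\}$ are compact and convex in $U$, and $\eta^\psi$, $q^\psi$, $S^\psi$ are continuous on them. If $\psi$ is convex, then $\eta^\psi$ is convex in $U$.

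\begin{theorem}[\cite{DiPerna,DCL,LPT,LPS}]\label{thm:planar}
{\rm(a)} For data with $N\le M$, the artificial viscosity approximations of the planar system converge almost everywhere, along a subsequence, to a global weak solution with $N\le M$. It satisfies $\eta^\psi_t+q^\psi_x\le0$, in the weak form including the initial data, for all convex $\psi\in C^2$.

{\rm(b)} Let $U_j$ be a sequence on an open subset of $\R^2$, with $N$ locally uniformly bounded. If $\eta^\psi(U_j)_t+q^\psi(U_j)_x$ is precompact in $H^{-1}_{loc}$ for all $\psi\in C^2$, then a subsequence of $U_j$ converges almost everywhere.
\end{theorem}

The $H^{-1}_{loc}$ hypothesis holds if, for each convex $\psi\in C^2$, the distributions $\eta^\psi(U_j)_t+q^\psi(U_j)_x$ are bounded above by locally uniformly bounded measures. Indeed, they are then locally bounded both as measures and in $W^{-1,\infty}$, so Murat's lemma \cite{Murat} applies. A general $\psi\in C^2$ is a difference of two convex functions.

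\begin{proof}[Proof of {\rm(ii)}]
Let $r_0>0$, and put $R=r_0/L$ and $k=2M\max\{1,(R_0/R)^\alpha\}$. By Proposition \ref{prop:in}, $Z\le k$ for $r\ge R$. By Proposition \ref{prop:out},
\[
N\le Vk\le CM(1+MT/r_0)^\alpha\quad\text{on }[0,T]\times[r_0,\infty).
\]
Applying this for all rational $r_0$, and with $T$ replaced by any smaller rational time, gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of {\rm(i)}]
Let $0<a\le1$ and $T>0$. By Lemma \ref{lem:ext}, an entropy solution on $\{r>a\}$ exists for a short time. As long as it exists within $[0,T]$, part (ii) bounds $N$ by $M'=CM(1+MT/a)^\alpha$. At any Lebesgue point of $t\mapsto U(t)\in L^1_{loc}$ we may restart with Lemma \ref{lem:ext}. The concatenation is an entropy solution, and it extends past the restarting time by an amount depending only on $n$, $\gamma$ and $a/M'$. Repeating this, we obtain a global entropy solution $U^a$, which satisfies \eqref{eq:main}.

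By \eqref{eq:main}, \eqref{eq:entropy} and Theorem \ref{thm:planar}(b), $U^a$ converges almost everywhere in $(0,\infty)^2$ along a sequence $a\to0$. The limit satisfies \eqref{eq:main} and Definition \ref{def:sol}(ii).

To reach the origin we use a version of the estimate of \cite{Schrecker}. Let $0<\eps\le1$, $\xi=\min\{1,(r-a)/\eps\}$ and $\zeta=\min\{1,(3-r)_+\}$. For $U^a$, we test the inequality for $v^2$ with $(2-\xi)\zeta$, and the inequality for $v_-^2$ with $2\xi\zeta$, as in Lemma \ref{lem:energy}. The combined entropy is generated by $2v^2-\xi v|v|\ge0$. The initial term is bounded by \eqref{eq:data}, and the terms containing $\zeta'$ by \eqref{eq:main}. Hence
\[
\frac1\eps\int_0^T\!\!\int_a^{a+\eps}q^{v|v|}(U^a)\,r^d\,dr\,dt\le C(M,T).
\]
By Lemma \ref{lem:alg}(a) and the inequality $\rho\le1+\rho N^3$, the solutions $U^a$ satisfy
\[
\int_0^T\!\!\int_0^\eps\rho(1+N^3)r^d\,dr\,dt\le C(M,T)\,\eps .
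\]
By Fatou's lemma, so does the limit, which gives Definition \ref{def:sol}(i). For $\psi=\pm1$ and $\psi=v^2$ we have $S^\psi=0$, so the region $r<\eps$ contributes $O(\eps)$ to \eqref{eq:entropy}, uniformly in $a$. Letting $a\to0$ and then $\eps\to0$ gives Definition \ref{def:sol}(iii).
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
For the stated $(n,\gamma)$, there are numbers $\Lambda<1+\alpha$, arbitrarily close to $1+\alpha$, for which \eqref{eq:Euler} has a non-zero solution
\[
(\sigma,u)(t,r)=(1-t)^{1/\Lambda-1}(\hat\sigma,\hat u)\big(r(1-t)^{-1/\Lambda}\big),\qquad 0\le t<1,
\]
whose profile is continuous on $\R^n$, smooth except possibly on one sphere, and tends to zero at infinity. For $\gamma<1+2/n$, this is \cite[Lemma 1.1]{MRRS}, where $\ell=1/\theta>n$ and $r_+=1+\alpha$. That lemma requires no non-degeneracy condition. For $(n,\gamma)=(3,5/3)$, it is \cite[Theorem 1.1]{SWWZ}, where $1+\alpha=3-\sqrt3$.

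Such a flow is bounded, continuous and piecewise smooth on $[0,T]$ for each $T<1$. It therefore satisfies \eqref{eq:entropy} with equality, and is an entropy solution with bounded data. Choose $y_0>0$ at which the profile is non-zero. Along the curve $r=y_0(1-t)^{1/\Lambda}$, the function $N$ is a positive multiple of $r^{1-\Lambda}$. So \eqref{eq:main} fails for every exponent below $\Lambda-1$.
\end{proof}

\appendix
\section{}

We construct local solutions outside a ball by operator splitting. The method is standard, see for instance \cite{DCL}. We include the argument in order to obtain the exact boundary inequalities of Definition \ref{def:sol} for all $\gamma>1$.

\begin{lemma}\label{lem:ext}
Let $a>0$, and let the data satisfy \eqref{eq:data}. Then there is an entropy solution on $[0,T]\times(a,\infty)$ with $T=a\log2/(2d\theta M)$.
\end{lemma}

\begin{proof}
Put $x=r-a$, and extend the data to $x\in\R$ with $\rho_0$ even and $u_0$ odd. System \eqref{eq:radial} is then the planar system with right side $-\omega uU$, where $\omega(x)=d\operatorname{sgn}(x)/(a+|x|)$.

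Fix a step $\tau>0$. On each interval $[(j-1)\tau,j\tau)$, let $U^\tau$ be a planar solution from Theorem \ref{thm:planar}(a). We may take $\rho$ even and $u$ odd, since the viscous approximations preserve this symmetry. Let $U_j$ be the weak limit of $U^\tau(t)$ as $t\uparrow j\tau$, let $u_j$ be its velocity, and restart from $e^{-\tau\omega u_j}U_j$. While $N\le2M$, each restart multiplies the bound on $N$ by at most $\exp(2d\theta M\tau/a)$. Hence $N\le2M$ on $[0,T]$.

Let $\psi\in C^2$ be convex. By weak lower semicontinuity, the planar entropy inequality holds up to time $j\tau$, with final value $\eta^\psi(U_j)$. Regarding $\eta^\psi$ as a function of $(\rho,u)$, we have $g^\psi:=u\rho\,\partial_\rho\eta^\psi=q^\psi-S^\psi$. A restart changes $\eta^\psi$ by $-\tau\omega g^\psi(U_j)+O(\tau^2)$. Therefore, in the weak form including the initial data,
\begin{equation}\label{eq:split}
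\eta^\psi(U^\tau)_t+q^\psi(U^\tau)_x\le\sum_j\big(-\tau\omega g^\psi(U_j)+O(\tau^2)\big)\delta_{t=j\tau}.
\end{equation}
By Theorem \ref{thm:planar}(b) and the remark after it, $U^\tau\to U$ almost everywhere along a sequence $\tau\to0$.

Let $\tilde U^\tau=U_j$ on $[(j-1)\tau,j\tau)$. We apply the planar equations and the planar energy inequality between $t$ and $j\tau$. They show that $\tilde U^\tau\rightharpoonup U$, and that every weak limit of $\eta^{v^2}(\tilde U^\tau)$ is at most $\eta^{v^2}(U)$. As the energy is strictly convex, $\tilde U^\tau\to U$ in $L^1_{loc}$. We can now pass to the limit in \eqref{eq:split}, obtaining
\[
\eta^\psi_t+q^\psi_x+\omega(q^\psi-S^\psi)\le0\quad\text{on }[0,T)\times\R ,
\]
with the given initial data. By approximation, this holds for all convex $\psi\in C^1$.

Testing with $\varphi r^d$, supported in $\{x>0\}$, gives \eqref{eq:entropy}. If $\psi$ is even, then $\eta^\psi$ is even in $x$, while $q^\psi$ and $S^\psi$ are odd. Testing with the even extension of $\varphi r^d$ then gives \eqref{eq:entropy} with no condition on $\varphi$ at $r=a$.
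\end{proof}

\begin{thebibliography}{99}

\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, arXiv:2208.09445.

\bibitem{Chen} G.-Q. Chen, \emph{Remarks on spherically symmetric solutions of the compressible Euler equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{127} (1997), 243--259.

\bibitem{CG} G.-Q. Chen and J. Glimm, \emph{Global solutions to the compressible Euler equations with geometrical structure}, Comm. Math. Phys. \textbf{180} (1996), 153--193.

\bibitem{CP} G.-Q. Chen and M. Perepelitsa, \emph{Vanishing viscosity solutions of the compressible Euler equations with spherical symmetry and large initial data}, Comm. Math. Phys. \textbf{338} (2015), 771--800.

\bibitem{CS} G.-Q. Chen and M. R. I. Schrecker, \emph{Vanishing viscosity approach to the compressible Euler equations for transonic nozzle and spherically symmetric flows}, Arch. Ration. Mech. Anal. \textbf{229} (2018), 1239--1279.

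\bibitem{CW} G.-Q. Chen and Y. Wang, \emph{Global solutions of the compressible Euler equations with large initial data of spherical symmetry and positive far-field density}, Arch. Ration. Mech. Anal. \textbf{243} (2022), 1699--1771.

\bibitem{DCL} X. Ding, G.-Q. Chen and P. Luo, \emph{Convergence of the fractional step Lax--Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics}, Comm. Math. Phys. \textbf{121} (1989), 63--84.

\bibitem{DiPerna} R. J. DiPerna, \emph{Convergence of the viscosity method for isentropic gas dynamics}, Comm. Math. Phys. \textbf{91} (1983), 1--30.

\bibitem{Guderley} G. Guderley, \emph{Starke kugelige und zylindrische Verdichtungsst\"osse in der N\"ahe des Kugelmittelpunktes bzw. der Zylinderachse}, Luftfahrtforschung \textbf{19} (1942), 302--311.

\bibitem{HLY} F. Huang, T. Li and D. Yuan, \emph{Global entropy solutions to multi-dimensional isentropic gas dynamics with spherical symmetry}, Nonlinearity \textbf{32} (2019); arXiv:1711.04430.

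\bibitem{JT} H. K. Jenssen and C. Tsikkou, \emph{Amplitude blowup in radial isentropic Euler flow}, SIAM J. Appl. Math. \textbf{80} (2020), 2472--2495.

\bibitem{Lax} P. D. Lax, \emph{Shock waves and entropy}, in: Contributions to Nonlinear Functional Analysis, Academic Press, 1971, 603--634.

\bibitem{LPS} P.-L. Lions, B. Perthame and P. E. Souganidis, \emph{Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates}, Comm. Pure Appl. Math. \textbf{49} (1996), 599--638.

\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, \emph{Kinetic formulation of the isentropic gas dynamics and $p$-systems}, Comm. Math. Phys. \textbf{163} (1994), 415--431.

\bibitem{LST} Y.-G. Lu, O. Sawada and N. Tsuge, \emph{Existence of a global attractor for the compressible Euler equation in a bounded interval}, arXiv:2306.01659.

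\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid I: Smooth self-similar inviscid profiles}, Ann. of Math. (2) \textbf{196} (2022), 567--778. Numbering as in arXiv:1912.10998.

\bibitem{Murat} F. Murat, \emph{L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$}, J. Math. Pures Appl. \textbf{60} (1981), 309--322.

\bibitem{Schrecker} M. R. I. Schrecker, \emph{Spherically symmetric solutions of the multi-dimensional, compressible, isentropic Euler equations}, arXiv:1901.09736.

\bibitem{SWWZ} F. Shao, S. Wang, D. Wei and Z. Zhang, \emph{Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases}, arXiv:2501.15701.

\bibitem{Tsuge} N. Tsuge, \emph{Global $L^\infty$ solutions of the compressible Euler equations with spherical symmetry}, J. Math. Kyoto Univ. \textbf{46} (2006), 457--524.

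\end{thebibliography}

\end{document}
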